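\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{main_thm}{Surface Gap Theorem~\ref{thm:gap}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb Z}
\def\A{\mathcal A}
\def\T{\mathcal T}

\begin{document}

\title[Very few or very many surface subgroups]{Hyperbolic groups contain very few or very many surface subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Up to conjugacy and commensurability, the number of quasiconvex surface subgroups of genus at most $g$ in a hyperbolic group is either bounded by a polynomial in $g$, or equal to $g^{2g}$ up to an exponential factor.
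\end{abstract}

\maketitle

\section{Introduction}

It is a long-standing question of Gromov whether a one-ended hyperbolic group has to contain the fundamental group of a closed hyperbolic surface. The answer is yes for closed hyperbolic $3$-manifold groups \cite{KM_immersing}, for random groups \cite{Calegari_Walker}, for random graphs of free groups \cite{Calegari_Wilton}, and for graphs of free groups with cyclic edge groups \cite{Wilton_essential}. Such constructions tend to produce a great many surfaces. For random graphs of free groups, Calegari and Wilton predicted at least $g^{Cg}$ of genus $g$ \cite[Remark~5.3.4]{Calegari_Wilton}.

In this paper we count surface subgroups in an {\em arbitrary} hyperbolic group. We show that there is a gap between polynomial growth and the largest possible growth, and that a single pair of intersecting surfaces is enough to cross it.

Earlier counting theorems concern hyperbolic $3$-manifolds:
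\begin{enumerate}
\item Masters \cite{Masters} gave an upper bound $g^{Cg}$ for closed manifolds, and a lower bound of the same form when there is a self-transverse totally geodesic surface;
\item Kahn--Markovic \cite{KM_counting} gave upper and lower bounds of the form $(Cg)^{2g}$ for all closed manifolds; and
\item Han--Rao--Wan \cite{HRW} studied cusped manifolds.
\end{enumerate}
The arguments of \cite{Masters,KM_counting} rest on pleated surfaces and on bending, and neither is available in a general hyperbolic group. There one has the theorem of Gromov and Delzant \cite{Gromov,Delzant} that each genus accounts for finitely many conjugacy classes; see also \cite{Barnard}.

\subsection{Precise statement of main theorem}

A {\em surface subgroup of genus $g$} is a subgroup isomorphic to the fundamental group of the closed orientable surface of genus $g\ge 2$. Two subgroups are {\em commensurable} if their intersection has finite index in both. For a hyperbolic group $G$, let $s(g)$ be the number of conjugacy classes of surface subgroups of genus at most $g$. Let $c(g)$ be the number of quasiconvex surface subgroups of genus at most $g$, counted up to conjugacy and commensurability. Thus $c(g)\le s(g)$. The finite covers of a single surface already number roughly $g^{2g}$ \cite{Muller_Puchta}, so it is $c(g)$ that measures the supply of really different surfaces.

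We say that $G$ has {\em isolated surfaces} if any two quasiconvex surface subgroups with nontrivial intersection are commensurable. The two subgroups are allowed to be conjugate.

\begin{main_thm}
For every hyperbolic group $G$ there is a constant $C$ with the following properties.
\begin{enumerate}
\item $s(g)\le (Cg)^{2g}$ for all $g\ge 2$.
\item If $G$ has isolated surfaces, then $c(g)\le g^C$ for all $g\ge 2$.
\item Otherwise $c(g)\ge (g/C)^{2g}$ for all sufficiently large $g$.
\end{enumerate}
\end{main_thm}

No assumption is made on torsion, dimension or residual finiteness. In \S~\ref{section:graphs} we show that (3) applies to
\begin{itemize}
\item every one-ended hyperbolic graph of free groups with cyclic edge groups, other than the fundamental group of a closed surface; and
\item a random amalgam of free groups over a subgroup of rank at least $2$, with probability tending to $1$.
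\end{itemize}
The first statement is a sharp quantitative form of Wilton's theorem. The second confirms the prediction of Calegari and Wilton for these amalgams, with the optimal exponent, and for commensurability classes.

We do not answer Gromov's question, and we produce no surface in a group that was not already known to contain one. What the theorem shows is that the strongest quantitative form of the question is equivalent to finding two surfaces that meet.

Parts (1) and (2) come from a substitute for the Gauss--Bonnet theorem: an incompressible surface in $G$ can be tiled by $O(g)$ relators (Theorem~\ref{thm:area}). Arenas--Wise \cite{Arenas_Wise} proved linear isoperimetric inequalities for surface diagrams of a fixed topological type; our concern is the dependence on the genus, which we control with graph separators. Given the area bound, we count as in \cite{KM_counting}. For (3) we follow the idea of \cite{Masters,KM_counting} of cutting a large cover along a curve and splicing in something else. Bending is replaced by a coarse combination argument of the kind used in \cite{Gitik,Baker_Cooper}.

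\section{Hyperbolic groups}

\subsection{Conventions}

Fix a hyperbolic group $G$ and a finite presentation for it, with generating set $\A$ and with relators of length between $1$ and $\ell$. Let $d$ be the metric on the Cayley graph, let $|x|=d(1,x)$, and let $(x|y)_p$ be the Gromov product. Choose $\delta\ge 1$ so that geodesic triangles are $\delta$-thin and
\begin{equation}\label{eq:four_point}
(x|z)_p\ge \min\{(x|y)_p,(y|z)_p\}-\delta .
\end{equation}
Then $d(p,[x,y])\le (x|y)_p+\delta$, and each side of a geodesic quadrilateral lies within $2\delta$ of the other three.

We use the following facts from \cite[III.H and III.$\Gamma$]{BH}. The group $G$ has a linear isoperimetric inequality. An infinite cyclic subgroup has finite index in its centralizer. Quasigeodesics stay close to geodesics. Quasiconvex subgroups are finitely generated and quasi-isometrically embedded, and the intersection of two of them is quasiconvex.

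\subsection{Short conjugators}

\begin{lemma}\label{lem:conjugator}
There is a constant $B_0$ such that, if $u\in G$ has infinite order and $v=t^{-1}ut$, then the coset $\langle u\rangle t$ contains an element of length at most $|u|+|v|+B_0$.
\end{lemma}
\begin{proof}
We may assume that $t$ is a shortest element of its coset. Let $\sigma$ be a geodesic from $1$ to $t$. Call a vertex $y$ of $\sigma$ {\em central} if $d(1,y)>|u|+2\delta$ and $d(y,t)>|v|+2\delta$. It suffices to bound the number of central vertices.

The geodesics $\sigma$ and $u\sigma$ are opposite sides of a quadrilateral whose other sides have lengths $|u|$ and $|v|$. So a central vertex $y$ is within $2\delta$ of $uy'$ for some $y'\in\sigma$. The inequalities $d(1,ut)\ge |t|$ and $d(u,t)\ge |t|$ give
\[
|t|\le d(1,y)+2\delta+d(y',t)\quad\text{and}\quad |t|\le d(1,y')+2\delta+d(y,t).
\]
Hence $d(y,y')\le 2\delta$, and $w=y^{-1}uy$ has length at most $4\delta$.

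Suppose that distinct central vertices $y_1,y_2$, in this order along $\sigma$, give the same $w$. Then $y_1^{-1}y_2$ centralizes $w$. It is not a power of $w$, for otherwise $y_2=u^ky_1$ for some $k$, and $|u^{-k}t|\le d(1,y_1)+d(y_2,t)<|t|$. So each $w$ arises at most as often as the index of $\langle w\rangle$ in its centralizer, and there are only finitely many possibilities for $w$.
\end{proof}

\subsection{Broken geodesics}

The next lemma is standard. We include a proof because the first and last segments are allowed to be short.

\begin{lemma}\label{lem:broken}
Let $\kappa\ge 0$ and $k\ge 1$. Suppose that $z_0,\ldots,z_{k+1}$ satisfy $(z_{t-1}|z_{t+1})_{z_t}\le\kappa$ for $1\le t\le k$, and $d(z_t,z_{t+1})>4(\kappa+\delta)$ for $1\le t\le k-1$. Then $[z_0,z_{k+1}]$ lies within $\kappa+5\delta$ of $\bigcup_t[z_t,z_{t+1}]$. If $k\ge 2$, then $z_0\ne z_{k+1}$.
\end{lemma}
\begin{proof}
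We claim that $(z_0|z_{t+1})_{z_t}\le\kappa+\delta$ for $1\le t\le k$. This holds for $t=1$. If it holds for some $t<k$, then
\[
(z_0|z_t)_{z_{t+1}}=d(z_t,z_{t+1})-(z_0|z_{t+1})_{z_t}>\kappa+2\delta,
\]
and \eqref{eq:four_point} at $z_{t+1}$ gives the claim for $t+1$. It follows that
\[
d(z_0,z_{k+1})\ge \sum_{t=0}^k d(z_t,z_{t+1})-2k(\kappa+\delta),
\]
which is positive if $k\ge 2$.

Running the same argument backwards gives $(z_{t+1}|z_{k+1})_{z_t}>\kappa+2\delta$ for $1\le t<k$. With the claim and \eqref{eq:four_point}, this shows that $(z_0|z_{k+1})_{z_t}\le\kappa+2\delta$ for $1\le t\le k$. So each $z_t$ is within $\kappa+3\delta$ of a point $w_t$ of $[z_0,z_{k+1}]$; we take $w_0=z_0$ and $w_{k+1}=z_{k+1}$. The subsegments $[w_t,w_{t+1}]$ cover this geodesic, and each lies within $\kappa+5\delta$ of $[z_t,z_{t+1}]$.
\end{proof}

\section{Pictures}

\subsection{Pictures on surfaces}

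We use the duals of van Kampen diagrams, as in \cite{Rourke}.

\begin{definition}
A {\em picture} on a compact oriented surface consists of finitely many disjoint closed disks in the interior, called {\em vertices}, and a compact $1$-manifold properly embedded in the complement of their interiors. Each component of the $1$-manifold, called an {\em arc} even if it is closed, has a transverse orientation and a label in $\A$. The boundary of each vertex must read a cyclic permutation of a relator or its inverse.
\end{definition}

A path that misses the vertices and is transverse to the arcs reads a word, whose value in $G$ depends only on the homotopy class of the path. So a picture determines a homomorphism from the fundamental group to $G$, up to conjugacy. By the isoperimetric inequality there is a constant $B_1$ such that every word $w$ representing $1$ is the boundary word of a picture on a disk with at most $B_1\cdot\mathrm{length}(w)$ vertices.

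Let $S$ be a closed oriented surface of genus $g\ge 2$. Cutting $S$ into a polygon shows that every homomorphism $\phi:\pi_1(S)\to G$ comes from a picture.

\begin{definition}
The homomorphism $\phi$ is {\em incompressible} if every essential simple closed curve has image of infinite order. Two homomorphisms are {\em equivalent} if they differ by a conjugation in $G$ and an orientation-preserving homeomorphism of $S$. A picture is {\em minimal} for $\phi$ if it has the fewest vertices among pictures representing homomorphisms equivalent to $\phi$.
\end{definition}

Injective homomorphisms are incompressible, and equivalent homomorphisms have conjugate images. For the rest of this section $\phi$ is incompressible, and all constants depend only on the presentation of $G$.

\begin{lemma}\label{lem:annulus}
There is a constant $B$ with the following property. In a minimal picture, let $Z\subset S$ be a disk or an essential annulus whose boundary misses the vertices and crosses the arcs transversely $m$ times. Then $Z$ contains at most $Bm$ vertices.
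\end{lemma}
\begin{proof}
If $Z$ is a disk, replace the picture on $Z$ by one with the same boundary and at most $B_1m$ vertices. This does not change the homomorphism.

Suppose $Z$ is an annulus. Choose a path across it, reading $t$, and let $u$ and $v$ be the coherently oriented boundary words based at its ends, so that $v=t^{-1}ut$ in $G$. Since $u$ has infinite order, $m\ge 1$. By Lemma~\ref{lem:conjugator} some $u^kt$ is represented by a word $\tau$ of length at most $m+B_0$. Take a picture on a disk with boundary word $\tau^{-1}u\tau v^{-1}$ and at most $B_1(3m+2B_0)$ vertices, and glue the two sides labeled $\tau$. Substituting the result for the picture on $Z$ changes the homomorphism by a power of the Dehn twist in $Z$, so the equivalence class is unchanged.
\end{proof}

The vertices and the non-closed arcs of a picture on $S$ form an embedded graph $\Gamma$ of valence at most $\ell$.

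\begin{lemma}\label{lem:cellular}
There is a minimal picture for $\phi$ with no closed arcs. For such a picture, $\Gamma$ is connected and its complementary regions are disks.
\end{lemma}
\begin{proof}
A simple closed curve disjoint from a minimal picture reads the empty word, so it bounds a disk. By Lemma~\ref{lem:annulus} this disk contains no vertex. Applied to curves parallel to closed arcs, this shows that the closed arcs can be erased. Now $\Gamma$ is nonempty because $\phi$ is nontrivial, and we apply the same observation to the boundary curves of a regular neighborhood of $\Gamma$.
\end{proof}

\subsection{Linear area}

We need two results from graph theory. Djidjev--Venkatesan \cite{DV} show that a graph with $n$ vertices and valence at most $\ell$ that embeds in $S$ can be made planar by deleting $O(\sqrt{\ell gn})$ edges. Lipton--Tarjan \cite{LT} show that from a planar graph with $n$ vertices one can delete $O(n/\sqrt r)$ vertices so as to leave components with at most $r$ vertices. Together they give the following.

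\begin{lemma}\label{lem:separator}
There is a constant $B_2=B_2(\ell)$ such that, for every $r\ge 1$, a graph in $S$ with $n$ vertices and valence at most $\ell$ has a set $W$ of at most $B_2(\sqrt{gn}+n/\sqrt r)$ vertices whose deletion leaves components with at most $r$ vertices. \qed
\end{lemma}

\begin{theorem}[Linear area]\label{thm:area}
There is a constant $B_3$ such that a minimal picture for an incompressible surface of genus $g$ has at most $B_3g$ vertices.
\end{theorem}
\begin{proof}
Let $n$ be the number of vertices. Fix $r$ so that $(1+B\ell)B_2/\sqrt r\le 1/2$, and apply Lemma~\ref{lem:separator} to $\Gamma$. For each component $Q$ of $\Gamma-W$, let $N_Q$ be a thin regular neighborhood of the union of its vertices and the arcs between them. These subsurfaces are disjoint. If $\partial N_Q$ crosses the arcs $m_Q$ times, then $\sum_Q m_Q\le \ell|W|$, because each crossing is on an arc from $Q$ to $W$.

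If $N_Q$ lies in a disk, let $Z_Q$ be a disk that contains $N_Q$ and is bounded by a component of $\partial N_Q$. Otherwise let $Z_Q$ be the union of $N_Q$ and the disks bounded by its inessential boundary curves. In the second case every boundary curve of $Z_Q$ is essential, so $Z_Q$ is an essential annulus or has negative Euler characteristic. In all cases $\partial Z_Q\subset\partial N_Q$.

If $Z_Q$ is a disk or an annulus, then $Q$ has at most $Bm_Q$ vertices by Lemma~\ref{lem:annulus}. The remaining $Z_Q$ are pairwise disjoint, since none of the corresponding $N_Q$ lies in a disk. They have essential boundary and negative Euler characteristic, so there are at most $2g-2$ of them. Therefore
\[
n\le |W|+B\ell|W|+(2g-2)r\le (1+B\ell)B_2\sqrt{gn}+n/2+2gr .
\]
Dividing by $g$ gives a bound on $n/g$.
\end{proof}

Fix an integer $\lambda\ge\max\{2,\ell B_3\}$. By Lemma~\ref{lem:cellular} and Theorem~\ref{thm:area}, every incompressible $\phi$ is represented, up to equivalence, by a labeled graph $\Gamma\subset S$ with at most $\lambda g$ edges whose complementary regions are disks.

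\subsection{Counting pictures}

\begin{proposition}\label{prop:upper}
There is a constant $C$ such that, for each $g\ge 2$, there are at most $(Cg)^{2g}$ equivalence classes of incompressible homomorphisms $\pi_1(S)\to G$.
\end{proposition}
\begin{proof}
We count the possible graphs $\Gamma\subset S$ with $e$ edges, up to homeomorphism, by the method of \cite{KM_counting}. Choose a spanning tree of $\Gamma$, and a spanning tree of the dual graph that does not cross it. Call the edges of $\Gamma$ that cross the dual tree {\em chords}. Exactly $2g$ edges are neither tree edges nor chords. Their union with the tree has a single complementary disk, in which the chords are disjoint.

Walk once around the tree. At each step record whether one passes a tree edge for the first time, a tree edge for the second time, the end of a chord, or the end of one of the other $2g$ edges. There are at most $4^{2e}$ such records. To recover $\Gamma\subset S$ we need a pairing of the $4g$ ends of the last kind, for which there are at most $(4g)^{2g}$ choices. We then need a noncrossing pairing of the ends of chords around the complementary disk, for which there are at most $4^e$ choices. Finally there are $(2|\A|)^e$ ways to label and co-orient the edges. The total is at most
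\[
\sum_{e\le\lambda g}(128|\A|)^e(4g)^{2g}\le (Cg)^{2g}. \qedhere
\]
\end{proof}

\subsection{Short curves}

\begin{proposition}\label{prop:short}
There is a constant $C$ such that the image of an incompressible surface of genus $g$ contains an element of infinite order conjugate to one of length at most $C\log g$.
\end{proposition}
\begin{proof}
Let $\Theta$ be obtained from the graph dual to $\Gamma$ by deleting the edges that cross a spanning tree of $\Gamma$. Then $S-\Theta$ is a disk, so $\Theta$ has first Betti number $2g$, and every embedded cycle in $\Theta$ is nonseparating in $S$. Such a cycle reads a word with one letter for each edge. So it suffices to find a cycle in $\Theta$ of length $O(\log g)$.

Perform the following moves as long as possible: delete a vertex of valence at most $1$, or delete the edges and interior vertices of an embedded path of length $\lambda$ whose interior vertices have valence $2$. The first move does not change the Betti number. The second lowers it by at most $1$, and occurs at most $g$ times because $\Theta$ has at most $\lambda g$ edges. We are left with a nonempty graph with all valences at least $2$, and hence with at most $\lambda g$ vertices.

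If this graph has no cycle of length at most $\lambda$, then every non-backtracking path of length $\lambda$ has an interior vertex of valence at least $3$. So at least $2^k$ non-backtracking paths of length $k\lambda$ leave any given vertex. When $2^k>\lambda g$, two of them end at the same vertex, and their union contains a cycle of length at most $2k\lambda$.
\end{proof}

\section{Gluing surfaces}\label{section:gluing}

In this section $H_1$ and $H_2$ are incommensurable quasiconvex surface subgroups of $G$, and $K=H_1\cap H_2$ is nontrivial. The group $K$ is finitely generated. It has infinite index in $H_1$: otherwise it would not be free, and so would have finite index in $H_2$ as well.

\subsection{Outer half-planes}

For $j=1,2$, let $H_j$ act freely and cocompactly on a copy $P_j$ of the hyperbolic plane, preserving orientation. Sending a bounded fundamental domain to $1$ defines an $H_j$-equivariant map $f_j:P_j\to H_j\subset G$, which is a quasi-isometric embedding into $G$. The images of convex sets under $f_j$ are uniformly quasiconvex.

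Let $\Omega_K\subset P_1$ be the convex hull of the limit set of $K$; if $K$ is cyclic this is its axis. The group $K$ acts cocompactly on $\Omega_K$. The components of $P_1-\Omega_K$ are half-planes, and they fall into finitely many $K$-orbits. Let $U_1,\ldots,U_m$ be the closures of a set of representatives, and let $a_i=\partial U_i$. The stabilizer of $U_i$ in $K$ is an infinite cyclic group $A_i=\langle\gamma_i\rangle$. We choose the generator so that $U_i$ lies to the left of $a_i$ when $a_i$ is oriented by $\gamma_i$. Since $\gamma_i\in H_2$, it also has an oriented axis $b_i\subset P_2$.

Choose $D$ so that, for all $i$, both $f_1(a_i)$ and $f_2(b_i)$ are within Hausdorff distance $D$ of $A_i$. Put
\[
Y_i=\{x\in H_1 : d(x,f_1(U_i))\le D\}.
\]
The sets $Y_i$ and $H_2$ are quasiconvex and $A_i$-invariant, and both contain $A_i$.

\begin{lemma}\label{lem:transverse}
There is a constant $\kappa$ with the following property. Suppose that one of $x,y$ lies in $Y_i$ and the other in $H_2$, and let $p$ be a point of $A_i$ nearest to $x$. Then $(x|y)_p\le\kappa$.
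\end{lemma}
\begin{proof}
Let $w$ be the point of $[p,x]$ at distance $(x|y)_p$ from $p$. It is within $\delta$ of $[p,y]$, so it is a bounded distance from both $Y_i$ and $H_2$.

A point close to both $H_1$ and $H_2$ is a bounded distance from $K$. Indeed, if $x_j,x_j'\in H_j$ and $x_1^{-1}x_2=x_1'^{-1}x_2'$, then $x_1x_1'^{-1}\in K$; and we need only fix one pair $x_1',x_2'$ for each of the finitely many short values of $x_1^{-1}x_2$.

Thus $w$ is a bounded distance from both $f_1(\Omega_K)$ and $f_1(U_i)$. Every path in $P_1$ from $\Omega_K$ to $U_i$ meets $a_i$, so $w$ is a bounded distance from $A_i$. But $d(w,A_i)=d(w,p)=(x|y)_p$, by the choice of $p$.
\end{proof}

\subsection{Pieces}

Choose $R$ so large that the following holds for all $i,i'$. If $x,x'\in H_1$ and the geodesics $xa_i$ and $x'a_{i'}$ are at least $R$ apart, or if $x,x'\in H_2$ and $xb_i$ and $x'b_{i'}$ are at least $R$ apart, then
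\begin{equation}\label{eq:far}
d(xA_i,x'A_{i'})>4(\kappa+\delta).
\end{equation}

Scott's theorem \cite{Scott} says that if $L$ is a finitely generated subgroup of $H_j$, then any compact subset of $P_j/L$ embeds in $P_j/H'$ for some finite index subgroup $H'$ of $H_j$ containing $L$.

Apply it first to the closed $R$-neighborhood of $\Omega_K/K$. Remove $\Omega_K/K$ from the resulting finite cover of $P_1/H_1$, and let $V$ be the metric completion of one component of what remains. This is a compact surface with geodesic boundary, and its boundary curves are some of the $a_i/A_i$. We discard the other indices and renumber, so that all of $1,\ldots,m$ occur.

Apply it next to the closed $R$-neighborhood of $b_i/A_i$. We get a finite cover of $P_2/H_2$ in which $b_i/A_i$ is a simple closed geodesic with an embedded $R$-collar. We may assume that this geodesic is nonseparating: if it separates, pass to a double cover which is connected over both sides. For $i\ge 2$, let $T_i$ be the result of cutting this cover along $b_i/A_i$.

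The piece $T_1$ will vary. Let $P_2/H$ be the cover just chosen for $i=1$, and let $h\ge 2$ be its genus. Let $J$ be any subgroup of finite index $n$ in $H$ that contains $\gamma_1$. Then $b_1/A_1$ is a nonseparating simple closed geodesic in $P_2/J$ with an embedded $R$-collar. Let $T_1$ be the result of cutting $P_2/J$ along this one curve. Let $\Omega_J\subset P_2$ be the closure of the component of $P_2-Jb_1$ immediately to the left of $b_1$, and let $L_J$ be its stabilizer in $J$. Thus $T_1=\Omega_J/L_J$.

Each $T_i$ is connected and has two boundary curves, lying to the left of one and to the right of the other. For each $i$ fix an $A_i$-equivariant homeomorphism $a_i\to b_i$. Take two copies of $V$. Glue the $i$th boundary curve of the first copy to the curve which has $T_i$ on its right, and that of the second copy to the curve which has $T_i$ on its left. Reversing the orientation of the second copy, we see that the result is a closed connected oriented surface $S_J$. Its genus is
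\begin{equation}\label{eq:genus}
n(h-1)+g_0,
\end{equation}
where $g_0$ does not depend on $J$. We call the copies of $V$ the pieces of {\em type $1$}, and the $T_i$ the pieces of {\em type $2$}.

\subsection{Galleries}

The space $G\times_{H_j}P_j$ is a disjoint union of planes $xP_j$, one for each coset $xH_j$, and is a principal $G$-cover of $P_j/H_j$. Pull this cover back to each piece of type $j$. Over the $i$th boundary curve of $V$ we get $G\times_{A_i}a_i$, and over either boundary curve of $T_i$ we get $G\times_{A_i}b_i$. So these covers glue up to a principal $G$-cover of $S_J$.

Call the components of the covers of the pieces {\em regions}, and their boundary components {\em lines}. A region $\Omega$ of type $j$ is a copy of a convex subset of some $xP_j$. The map $xp\mapsto xf_j(p)$ takes it to a uniformly quasiconvex set $F(\Omega)\subset xH_j$, and we call $xH_j$ the {\em coset} of $\Omega$. A line $l$ has the form $xa_i$, glued to $xb_i$, and we put $A(l)=xA_i$. The region on its type $1$ side lies in $xU_i$, and the region on its type $2$ side has coset $xH_2$. We record three consequences of the construction.
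\begin{enumerate}
\item[(a)] If $l$ bounds $\Omega$, then $A(l)$ lies within $D$ of $F(\Omega)$.
\item[(b)] If $\Omega$ is adjacent to the line $xa_i$, then $F(\Omega)$, and $A(l')$ for every line $l'$ bounding $\Omega$, lie in $xY_i$ if $\Omega$ has type $1$, and in $xH_2$ if $\Omega$ has type $2$.
\item[(c)] Distinct lines $l,l'$ bounding a region are at least $R$ apart. So $A(l)$ and $A(l')$ are more than $4(\kappa+\delta)$ apart, by \eqref{eq:far}.
\end{enumerate}

A {\em gallery of length $k$} is a sequence of regions $\Omega_0,\ldots,\Omega_k$ and lines $l_1,\ldots,l_k$, where $\Omega_{t-1}$ and $\Omega_t$ are the two sides of $l_t$, and $l_t\ne l_{t+1}$. The types of the regions alternate.

\begin{lemma}\label{lem:gallery}
There is a constant $\mu$, independent of $J$, such that the following hold for every gallery of length $k$ and every $y\in F(\Omega_k)$.
\begin{enumerate}
\item If $x\in F(\Omega_0)$, then $[x,y]$ lies within $\mu$ of $\bigcup_tF(\Omega_t)$.
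\item If $k\ge 2$, then $y\notin F(\Omega_0)$. If moreover $\Omega_0$ has type $2$, then $y$ is not in the coset of $\Omega_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $k\ge 1$. Let $x$ be a point of $F(\Omega_0)$ or, if $\Omega_0$ has type $2$, any point of its coset. Put $z_0=x$ and $z_{k+1}=y$. For $t=1,\ldots,k$ in turn, let $z_t$ be a point of $A(l_t)$ nearest to $z_{t-1}$.

By (b), a translate of Lemma~\ref{lem:transverse} applies at each $l_t$, and gives $(z_{t-1}|z_{t+1})_{z_t}\le\kappa$. By (c), the other hypothesis of Lemma~\ref{lem:broken} holds too. So $x\ne y$ if $k\ge 2$, which proves (2). In the situation of (1), each segment $[z_t,z_{t+1}]$ is uniformly close to $F(\Omega_t)$, by (a) and quasiconvexity, and Lemma~\ref{lem:broken} completes the proof.
\end{proof}

Regard $\Omega_J$ as a region over $T_1$, with coset $H_2$. Its stabilizer in $G$ is $L_J$. Let $\Sigma_J$ be the component of the $G$-cover of $S_J$ that contains it, and let $G_J$ be the stabilizer of $\Sigma_J$. Write $F_J$ for the union of the sets $F(\Omega)$ over all regions of $\Sigma_J$.

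\begin{proposition}\label{prop:glued}
There is a constant $N$, independent of $J$, such that:
\begin{enumerate}
\item $G_J$ is isomorphic to $\pi_1(S_J)$;
\item $F_J$ is $\mu$-quasiconvex and consists of at most $Nn$ orbits of $G_J$, so that $G_J$ is quasiconvex; and
\item $G_J\cap H_2=L_J$.
\end{enumerate}
\end{proposition}
\begin{proof}
A cycle in the graph dual to the lines would give a gallery of length at least $2$ from a region to itself. This is impossible by Lemma~\ref{lem:gallery}. So $\Sigma_J$ is a tree of simply connected regions glued along lines, and is the universal cover of $S_J$. This proves (1).

Quasiconvexity of $F_J$ is Lemma~\ref{lem:gallery}(1). Fix a cell structure on $P_2/H$ in which $b_1/A_1$ is a subcomplex. Then $T_1$ has $O(n)$ cells, and each lift of a cell contributes boundedly many points to $F_J$. The other pieces do not depend on $J$. This proves (2).

If $x\in G_J\cap H_2$, then $x\Omega_J$ is a region of $\Sigma_J$ of type $2$ with coset $H_2$. Were it different from $\Omega_J$, the gallery joining them would have length at least $2$, contrary to Lemma~\ref{lem:gallery}(2). So $x\in L_J$. The reverse inclusion is clear.
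\end{proof}

\section{Counting surfaces}

\subsection{Counting covers}

We keep the notation of \S~\ref{section:gluing}.

\begin{lemma}\label{lem:covers}
For $n\ge 3$, at least $(n!)^{2h-2}/(2n)$ subgroups of index $n$ in $H$ contain $\gamma_1$.
\end{lemma}
\begin{proof}
Since $\gamma_1$ represents a nonseparating simple closed curve, it is the first generator in a standard presentation of $H$. Let $Q$ be a symmetric group and let $\sigma\in Q$. By Frobenius' formula, an element $x$ is a product of $h-1$ commutators in $|Q|^{2h-3}\sum_\chi\chi(x)\chi(1)^{3-2h}$ ways, the sum being over irreducible characters. Also $\sum_{\tau\in Q}\chi([\sigma,\tau])=|Q|\chi(\sigma)^2/\chi(1)$. So the number of homomorphisms $H\to Q$ taking $\gamma_1$ to $\sigma$ is
\[
|Q|^{2h-2}\sum_\chi \frac{\chi(\sigma)^2}{\chi(1)^{2h-2}} .
\]

Let $\sigma$ be one of the $(n-2)!$ cycles of length $n-1$ that fix the letter $1$. The trivial character shows that at least $(n!)^{2h-2}$ actions of $H$ on $n$ letters take $\gamma_1$ to $\sigma$. An intransitive one fixes $1$, so it is an action on $n-1$ letters. In that symmetric group $\sum_\chi\chi(\sigma)^2=n-1$, the order of the centralizer of $\sigma$. So there are at most $(n-1)((n-1)!)^{2h-2}\le (n!)^{2h-2}/2$ intransitive actions. For each transitive action the stabilizer of $1$ has index $n$ and contains $\gamma_1$, and each subgroup arises from at most $(n-1)!$ actions.
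\end{proof}

\begin{lemma}\label{lem:distinct}
If $G_J$ and $G_{J'}$ are commensurable, then $J=J'$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:glued}(3), $L_J$ and $L_{J'}$ are commensurable, so they have the same limit set in $\partial P_2$. Its convex hull is $\Omega_J=\Omega_{J'}$.

It remains to recover $J$ from $\Omega_J$. Let $E$ be the set of $x\in H$ such that $xb_1$ is a boundary line of $\Omega_J$. Every boundary line is a $J$-translate of $b_1$, and the stabilizer of $b_1$ in $H$ is $A_1\subset J$; so $E\subset J$. On the other hand $E$ contains $L_J$, and it contains a stable letter for the HNN splitting of $J$ along $b_1/A_1$. Therefore $E$ generates $J$.
\end{proof}

\begin{lemma}\label{lem:conjugates}
There is a constant $N'$ such that, for each $J$ of index $n$, there are at most $N'n$ subgroups $J'$ for which some conjugate of $G_{J'}$ is commensurable with $G_J$.
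\end{lemma}
\begin{proof}
Suppose $xG_{J'}x^{-1}$ is commensurable with $G_J$. The two groups have the same limit set in $\partial G$, which is also the limit set of $F_J$. Since $\gamma_1\in G_{J'}$, both ends of the quasigeodesic $xA_1$ lie in this limit set. As $F_J$ is $\mu$-quasiconvex, $x$ lies within a distance of $F_J$ that is independent of $J$ and $J'$. By Proposition~\ref{prop:glued}(2), there are $O(n)$ possibilities for the coset $G_Jx$. This coset determines $x^{-1}G_Jx$, and hence determines $J'$ by Lemma~\ref{lem:distinct}.
\end{proof}

\subsection{The Surface Gap Theorem}

\begin{theorem}[Surface Gap]\label{thm:gap}
For every hyperbolic group $G$ there is a constant $C$ with the following properties.
\begin{enumerate}
\item $s(g)\le (Cg)^{2g}$ for all $g\ge 2$.
\item If $G$ has isolated surfaces, then $c(g)\le g^C$ for all $g\ge 2$.
\item Otherwise $c(g)\ge (g/C)^{2g}$ for all sufficiently large $g$.
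\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) follows from Proposition~\ref{prop:upper} by summing over the genus.

By Proposition~\ref{prop:short}, each class counted by $c(g)$ has a representative containing a nontrivial element of length $O(\log g)$. If $G$ has isolated surfaces, representatives of different classes cannot contain the same nontrivial element. So $c(g)$ is at most the size of a ball of radius $O(\log g)$, which proves (2).

If $G$ does not have isolated surfaces, the construction of \S~\ref{section:gluing} applies. Given a large $g$, put $n=\lfloor (g-g_0)/(h-1)\rfloor$. By \eqref{eq:genus} and Proposition~\ref{prop:glued}, each $J$ of index $n$ gives a quasiconvex surface subgroup of genus at most $g$. Lemmas~\ref{lem:covers} and~\ref{lem:conjugates} give
\[
c(g)\ge \frac{(n!)^{2h-2}}{2N'n^2}\ge\frac{(n/3)^{(2h-2)n}}{2N'n^2}.
\]
Since $(2h-2)n=2g-O(1)$, this proves (3).
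\end{proof}

\section{Graphs of free groups}\label{section:graphs}

\subsection{Minimal subtrees}\label{subsection:trees}

Let $G$ be the fundamental group of a graph of groups, with Bass--Serre tree $\T$. Suppose that a closed surface is glued from pieces which map injectively to the vertex groups, along curves which map to the edge groups. Suppose also that the induced map from the tree dual to the lifted curves to $\T$ is locally injective. Then that map is an embedding, and the surface group embeds in $G$. The dual tree is identified with the minimal invariant subtree of the surface subgroup, and its edge stabilizers are the cyclic groups carried by the curves.

Commensurable subgroups have the same minimal subtree, and commensurable edge stabilizers in it. This is how we shall tell surfaces apart.

\subsection{Cyclic edge groups}

Let $F$ be a non-cyclic free group of finite rank, and let $\underline w$ be a finite malnormal family of maximal cyclic subgroups. Call the conjugates of these subgroups the {\em lines} of the pair $(F,\underline w)$. The pair is {\em irreducible} if $F$ has no free splitting relative to $\underline w$. It is {\em rigid} if, in addition, it has no cyclic splitting relative to $\underline w$ and is not a pair of pants.

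A map of a compact surface, possibly disconnected, to $F$ with boundary in $\underline w$ is {\em essential} if, on each component, it is $\pi_1$-injective and takes distinct boundary components of the universal cover to distinct lines. It is {\em admissible} if the boundary has the same positive total degree over each member of $\underline w$. By malnormality, the components of an essential surface have negative Euler characteristic. We use two theorems of Wilton.
\begin{enumerate}
\item[(W1)] Every irreducible pair has an admissible essential surface \cite[Theorem~D and the comment following it]{Wilton_essential}.
\item[(W2)] A rigid pair has a finite cover such that, in every further finite cover, deleting any one member of the peripheral family leaves an irreducible pair \cite[Theorem~8]{Wilton_one_ended}.
\end{enumerate}

\begin{corollary}\label{cor:cyclic}
Let $G$ be a one-ended hyperbolic group which splits as a finite graph of finitely generated free groups with cyclic edge groups. Unless $G$ is the fundamental group of a closed surface, there is a constant $C$ such that
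\[
(g/C)^{2g}\le c(g)\le s(g)\le (Cg)^{2g}
\]
for all sufficiently large $g$.
\end{corollary}
\begin{proof}
Every finitely generated subgroup of $G$ is quasiconvex \cite{Bigdely_Wise}. So it suffices to find two incommensurable surface subgroups with nontrivial intersection.

Let $\T$ be the JSJ tree of $G$ \cite{Bowditch,Guirardel_Levitt}, in its bipartite form. The vertices of one kind have maximal cyclic stabilizers and finite valence at least $2$. Each vertex of the other kind, with its incident edge groups, is either a compact surface with its boundary or a rigid pair. Here rigid vertex groups are free, because they are elliptic in the given splitting. Since $G$ is not the fundamental group of a closed surface, either there is a rigid vertex, or some cyclic vertex has valence at least $3$.

We first recall how to close up surfaces, as in \cite{Wilton_essential}. Choose an admissible essential surface for each orbit of non-cyclic vertices, using (W1). Pass to finite covers, so that for some $M$ every boundary curve represents the $M$th power of a generator of the adjacent cyclic vertex group. Such covers exist because hyperbolic $2$-orbifolds have finite manifold covers. Taking several copies of each component, we can keep admissibility, and make the total degree the same over every edge group.

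Let $z$ be a representative of an orbit of cyclic vertices, of valence $k$. An edge group of index $q$ in the stabilizer of $z$ accounts for $q$ edges at $z$, and the number of boundary curves over it is proportional to $q$. So the curves can be shared equally among the $k$ edges. After taking $k-1$ copies if necessary, we can pair them off so that every pair of distinct edges at $z$ is used equally often, and no curve is paired with one on the same edge. Join each pair of curves by an annulus at $z$. Doing this for every orbit gives a closed surface, each component of which is as in \S~\ref{subsection:trees}. We replace nonorientable components by their orientation covers.

Suppose some $z$ has three distinct edges $e_1,e_2,e_3$. We obtain one surface subgroup whose minimal subtree contains just the edges $e_1,e_2$ at $z$, and another whose minimal subtree contains just $e_1,e_3$. They are incommensurable, and both contain a finite index subgroup of the stabilizer of $z$.

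Suppose instead that $v$ is a rigid vertex, with pair $(F,\underline w)$. Its lines correspond to the edges at $v$. The construction above gives a surface subgroup whose minimal subtree contains two edges $e,e'$ at $v$. Cyclic subgroups of $F$ are separable. So there is a finite index subgroup $\widehat F$, deep enough for (W2), under which $e$ and $e'$ lie in different orbits. Delete the peripheral subgroup of $\widehat F$ corresponding to $e$, and apply (W1). This gives an essential surface in $(F,\underline w)$, with a component whose universal cover has $e'$ among its boundary lines but not $e$.

This surface has the same degree over all members of $\underline w$ except the one below $e$, where its degree is smaller. Build such a surface with a deficit at each member of $\underline w$ in turn, and take multiples so that all the deficits are equal. Their union is admissible. Closing it up gives a surface subgroup whose minimal subtree contains $e'$ but not $e$. It is incommensurable with the first, and both contain a finite index subgroup of the stabilizer of $e'$.
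\end{proof}

\subsection{Random amalgams}

Fix free groups $F_1$, $F_2$ and $E$, each of finite rank at least $2$. Map each generator of $E$ to independent uniformly random reduced words of length $n$ in $F_1$ and in $F_2$. Calegari and Wilton \cite[\S~5]{Calegari_Wilton} show that the following hold with probability tending to $1$ as $n\to\infty$. The group $E$ embeds malnormally in each $F_j$, and $G=F_1*_EF_2$ is hyperbolic. Moreover, every finite collection of nontrivial elements of $E$ with zero sum in $H_1(E)$ bounds a compact oriented surface in each $F_j$, and these surfaces glue up as in \S~\ref{subsection:trees}.

\begin{corollary}\label{cor:random}
With probability tending to $1$, the amalgam $G$ has a constant $C$ such that
\[
(g/C)^{2g}\le c(g)\le s(g)\le (Cg)^{2g}
\]
for all sufficiently large $g$.
\end{corollary}
\begin{proof}
The edge group is malnormal and quasiconvex in $G$. The surface subgroups just described act cocompactly on their minimal subtrees, and meet the free vertex groups in finitely generated subgroups. So they are quasiconvex by \cite[Theorem~4.13]{Bigdely_Wise}.

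Let $a,b$ be two of the generators of $E$. With probability tending to $1$, the image of $a$ in $H_1(F_1)$ is nonzero. Let $H_1$ be a surface subgroup built from the collection $\{a,a^{-1}\}$, and let $H_2$ come from the component containing the curve $a$ of a surface built from $\{a,b,(ab)^{-1}\}$. After conjugating, both contain $a$.

In the second surface, the piece in $F_1$ adjacent to $a$ has null-homologous boundary, so it is also adjacent to $b$ or to $(ab)^{-1}$. Thus some edge in the minimal subtree of $H_2$ has stabilizer generated by a conjugate of $b$ or $ab$ in the corresponding copy of $E$. Every edge in the minimal subtree of $H_1$ has stabilizer generated by a conjugate of $a$ in that sense. No nontrivial power of $b$ or $ab$ is conjugate in $E$ to a power of $a$. So $H_1$ and $H_2$ are incommensurable, and Theorem~\ref{thm:gap} applies.
\end{proof}

\begin{remark}
Theorem~\ref{thm:gap}(3) is often easy to apply directly. It holds for a closed negatively curved manifold of any dimension containing two closed totally geodesic surfaces that cross along a closed geodesic. It also holds for a hyperbolic right-angled Coxeter group whose defining graph has two distinct induced cycles sharing a pair of nonadjacent vertices.
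\end{remark}

\begin{remark}
Free products of surface groups have isolated surfaces, and so would a counterexample to Gromov's question. We know of no one-ended hyperbolic group with isolated surfaces, other than those that are virtually surface groups. By Theorem~\ref{thm:gap}, if there are none, then the Kahn--Markovic counting law holds in every one-ended hyperbolic group that is not virtually a surface group.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Arenas_Wise} M. Arenas and D. T. Wise, \emph{Linear isoperimetric functions for surfaces in hyperbolic groups}, arXiv:2205.10096.

\bibitem{Baker_Cooper} M. Baker and D. Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in 3-manifolds}, J. Topol. \textbf{1} (2008).

\bibitem{Barnard} J. Barnard, \emph{Bounding surface actions on hyperbolic spaces}, arXiv:0709.2722.

\bibitem{Bigdely_Wise} H. Bigdely and D. T. Wise, \emph{Quasiconvexity and relatively hyperbolic groups that split}, Michigan Math. J. \textbf{62} (2013); arXiv:1211.1993.

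\bibitem{Bowditch} B. H. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. \textbf{180} (1998).

\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{Calegari_Walker} D. Calegari and A. Walker, \emph{Random groups contain surface subgroups}, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem{Calegari_Wilton} D. Calegari and H. Wilton, \emph{Random graphs of free groups contain surface subgroups}, arXiv:1303.2700.

\bibitem{Delzant} T. Delzant, \emph{L'image d'un groupe dans un groupe hyperbolique}, Comment. Math. Helv. \textbf{70} (1995).

\bibitem{DV} H. N. Djidjev and S. M. Venkatesan, \emph{Planarization of graphs embedded on surfaces}, Graph-Theoretic Concepts in Computer Science (WG 1995), Lecture Notes in Comput. Sci. \textbf{1017}, Springer, 1995.

\bibitem{Gitik} R. Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra \textbf{217} (1999).

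\bibitem{Gromov} M. Gromov, \emph{Hyperbolic groups}, Essays in group theory, MSRI Publ. \textbf{8}, Springer, 1987.

\bibitem{Guirardel_Levitt} V. Guirardel and G. Levitt, \emph{JSJ decompositions of groups}, Ast\'erisque \textbf{395} (2017).

\bibitem{HRW} X. H. Han, Z. Rao and J. Wan, \emph{Counting surface subgroups in cusped hyperbolic 3-manifolds}, arXiv:2602.20098.

\bibitem{KM_immersing} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. \textbf{175} (2012).

\bibitem{KM_counting} J. Kahn and V. Markovic, \emph{Counting essential surfaces in a closed hyperbolic three-manifold}, Geom. Topol. \textbf{16} (2012); arXiv:1012.2828.

\bibitem{LT} R. J. Lipton and R. E. Tarjan, \emph{Applications of a planar separator theorem}, SIAM J. Comput. \textbf{9} (1980).

\bibitem{Masters} J. D. Masters, \emph{Counting immersed surfaces in hyperbolic 3-manifolds}, Algebr. Geom. Topol. \textbf{5} (2005); arXiv:math/0205250.

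\bibitem{Muller_Puchta} T. W. M\"uller and J.-C. Puchta, \emph{Character theory of symmetric groups and subgroup growth of surface groups}, J. London Math. Soc. \textbf{66} (2002).

\bibitem{Rourke} C. P. Rourke, \emph{Presentations and the trivial group}, Topology of low-dimensional manifolds, Lecture Notes in Math. \textbf{722}, Springer, 1979.

\bibitem{Scott} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. \textbf{17} (1978); correction, \textbf{32} (1985).

\bibitem{Wilton_one_ended} H. Wilton, \emph{One-ended subgroups of graphs of free groups with cyclic edge groups}, Geom. Topol. \textbf{16} (2012); arXiv:1102.2866.

\bibitem{Wilton_essential} H. Wilton, \emph{Essential surfaces in graph pairs}, J. Amer. Math. Soc. \textbf{31} (2018); arXiv:1701.02505.

\end{thebibliography}

\end{document}
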